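\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\st}{{}^{*}}
\newcommand{\tN}{\widetilde N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Bounded Generation by conjugates]{Bounded Generation by conjugates of a semi-simple element: division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

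\begin{abstract}
Let $D$ be a central division algebra of composite degree over a number field $K$. We prove that every conjugacy class of the anisotropic group $\PGL_1(D)$ generates its normal closure in a bounded number of steps, and that every word has finite width in $\SL_1(D)$. Both results come from a normal subgroup theorem over an ultrapower of $K$. The key step turns commutation relations in a quotient of $D^\times$ into unipotent linear transformations of $D$, which play the part of the missing unipotent elements.
\end{abstract}

\maketitle

\section{Statement of Main Results}

In this paper we establish a form of bounded generation by semi-simple elements for the anisotropic groups attached to division algebras.

Recall that a group has {\bf bounded generation} (BG) if it is a product of finitely many cyclic subgroups. Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} proved that a linear group in characteristic zero consisting of semi-simple elements has (BG) only if it is virtually abelian. With Demeio \cite{CDRRZ1,CDRRZ2} they also measured the failure: over a number field, a product of $r$ cyclic groups with semi-simple generators has $O((\log H)^r)$ points of height at most $H$. They point out the need for substitutes for (BG) that can hold in anisotropic groups. Avni and Meiri \cite{AM} proposed the finiteness of the following invariant for conjugacy classes.

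\begin{defi}
The {\bf width} of a subset $\cC$ of a group is the least $r\le\infty$ such that every element of $\langle\cC\rangle$ is a product of at most $r$ elements of $\cC\cup\cC^{-1}$.
\end{defi}

Assuming the Generalized Riemann Hypothesis, it is shown in \cite{AM} that conjugacy classes have finite width in many $S$-arithmetic spin groups. For the group $\SL_1(D)$ of elements of reduced norm one in a division algebra, the question is difficult already for rational points. Noncentral normal subgroups of $\SL_1(D)$ have finite index, by an ergodic argument of Margulis \cite{Ma}. Their description, conjectured by Margulis and Platonov, was obtained in \cite{PR84,Ra,RP,Se,SS} using the classification of finite simple groups, and a recent preprint \cite{OAI} claims that conjecture for all types. These statements identify the normal closure of an element, but they do not bound the number of conjugates needed to fill it. We know of no earlier bound covering division algebras of arbitrarily large degree.

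Throughout, $K$ is a number field, $D$ is a central division $K$-algebra of \underline{composite} degree $n$, and $\Gamma=\SL_1(D)$.

\begin{theo}[First Main Theorem: bounded generation]\label{first}
Every subset of $\Gamma$ that is stable under conjugation by $D^\times$ has finite width.
\end{theo}

\begin{exam}
Let $D$ be the algebra of degree $6$ over $\Q$ with invariants $\frac12,\frac12,\frac13,\frac23$ at four primes. No completion of $D$ is a division algebra, so $\Gamma$ has no proper noncentral normal subgroup \cite{SS}. Let $f$ be the minimal polynomial of any noncentral element of $\Gamma$. By Theorem \ref{first}, every element of $\Gamma$ is a product of a bounded number of roots of $f$ in $D$ and their inverses. Thus semi-simple elements with \underline{prescribed eigenvalues} generate $\Gamma$ boundedly, although any finite product of the cyclic groups they generate is logarithmically sparse.
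\end{exam}

\begin{coro}\label{cor}
\begin{enumerate}
\item Every conjugacy class of $\PGL_1(D)=D^\times/K^\times$ has finite width.
\item For every group word $w$, the set of values of $w$ in $\SL_1(D)$ has finite width.
\end{enumerate}
\end{coro}

As in \cite{AM}, we turn boundedness into a structural question by passing to ultrapowers. Fix a non-principal ultrafilter on $\mathbb N$ and write $\st X$ for the ultrapower of a set $X$. Then $\st D$ is a division algebra with centre $\st K$, and it contains $D$. The places at which $D$ ramifies define a topology on $\st D$, see \S\ref{outline}.

Write $n=\ell m$, where $\ell$ is the smallest prime factor of $n$. In \S\ref{arith} we choose a cyclic extension $L/K$ of degree $\ell$ inside $D$. A generator $\sigma$ of its Galois group defines a grading
\begin{equation}\label{grading}
D=\bigoplus_{k\in\mathbb Z/\ell}D_k,\qquad D_k=\{y\in D;\ ay=y\sigma^k(a)\text{ for all }a\in L\}.
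\end{equation}

\begin{defi}
A {\bf binomial} is a nonzero element of $D$, or of $\st D$, with at most two nonzero components in \eqref{grading}.
\end{defi}

\begin{theo}[Open Centralizer Theorem]\label{open}
Let $N$ be a normal subgroup of $\st D^\times$ containing a noncentral element of $D$. Then for every binomial $X\in\st D$, the subgroup
$$Z(X)=\{P\in\st D^\times;\ XPX^{-1}P^{-1}\in N\}$$
is open.
\end{theo}

This leads to the following normal subgroup theorem, from which Theorem \ref{first} follows by a compactness argument.

\begin{theo}[Second Main Theorem: normal subgroups]\label{second}
Let $N$ be a normal subgroup of $\st D^\times$ containing a noncentral element of $D$. Then the centre of $\st D^\times/N$ has finite index, and $N\cap\st\Gamma$ has finite index in $\st\Gamma$.
\end{theo}

\begin{rema}[scope and effectiveness]
Our results concern rational points. We do not prove the conjecture of \cite{AM} on $S$-arithmetic groups with $S$ finite. Nor do we treat prime degree: the hypothesis $m\ge2$ is essential in our proof of Lemma \ref{additive}. The proofs use the finite index theorem, but not the Margulis--Platonov conjecture or the classification of finite simple groups. They give no explicit value for the width.
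\end{rema}

\section{Brief outline of proofs}\label{outline}

All the relations we use come from the fact that $x$ commutes with $x-1$. This is also the starting point of Segev's study of finite quotients of $D^\times$ in \cite{Se}.

\begin{lemma}\label{comm}
Let $A$ be a division ring and $N$ a normal subgroup of $A^\times$. Write $a\sim b$ if $a,b\in A^\times$ commute modulo $N$. Assume that all the elements below are nonzero.
\begin{enumerate}
\item If $\nu\in N$, then $a\sim a-\nu$.
\item If $a=b+c$, $c\sim a$ and $c\sim b$, then $a\sim b$.
\item If $c=a+p=a'+p'$, where $p\equiv p'\bmod N$, $c\sim a$ and $c\sim a'$, then $p\sim aa'^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $a\nu^{-1}$ commutes with $a\nu^{-1}-1$. For (2), note that $ac^{-1}=bc^{-1}+1$ commutes with $bc^{-1}$. In (3), the element $pc^{-1}=1-ac^{-1}$ commutes modulo $N$ with $ac^{-1}$ and with $a'c^{-1}$, hence with $aa'^{-1}$. So does $c$.
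\end{proof}

By (1), for $\gamma\in N$ the map $P\mapsto XP-\gamma P\gamma^{-1}$ preserves each coset $Z(X)P$, as long as it does not vanish. This map is \underline{linear}. When $X$ is a binomial it yields unipotent transformations, and then transvections. Their parameters form additive groups stable under conjugation by a large subgroup of $\st D_0^\times$, and the Hasse principle shows that such groups are open (\S\ref{arith}). This proves Theorem \ref{open} (\S\ref{central}). In \S\ref{ladder} we show that the quotient of $\st D^\times$ by $N$ and all binomials is abelian. The two facts are combined in \S\ref{end}.

\vskip2mm
\noindent{\bf Notation and conventions.} Let $\Sigma$ be the finite nonempty set of places $v$ at which $D_v=D\otimes K_v$ is not split, and let $n_v$ be the index of $D_v$. A finite-dimensional $K$-space $V$ carries the topology induced from $V_\Sigma=\prod_{v\in\Sigma}V\otimes K_v$. By weak approximation $V$ is dense in $V_\Sigma$, and its nonempty open subsets are Zariski dense, even when $V$ is viewed as a $\Q$-space. The ultraproducts of open subsets of $V$ form a basis for a topology on $\st V$. With it, $\st D$ is a topological division ring. Inclusions and density statements pass to ultrapowers coordinatewise, and we use this freely.

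Besides the Albert--Brauer--Hasse--Noether and Grunwald--Wang theorems \cite[Ch.~18]{Pi}, we need the following two results.

\begin{theo}[Margulis \cite{Ma}, see also {\cite[\S9.1]{PR}}]\label{margulis}
Every noncentral normal subgroup of $\Gamma$ has finite index.
\end{theo}

\begin{theo}[Wang \cite{Wa}; for the bound see {\cite[\S1.5]{PR}} and \cite{Dr}]\label{wang}
Every element of $\Gamma$ is a product of a bounded number of commutators of elements of $D^\times$. Equivalently, $\st\Gamma=[\st D^\times,\st D^\times]$.
\end{theo}

\section{Arithmetic ingredients}\label{arith}

By Grunwald--Wang there is a cyclic extension $L/K$ of prime degree $\ell$ with the following behaviour at each $v\in\Sigma$. If $n_v\mid m$, then $v$ splits completely. Otherwise $L_v$ is a field, unramified over $K_v$ when $v$ is finite. (A real place with $n_v\nmid m$ occurs only for $\ell=2$.) The index of $D\otimes L$ then divides $m$, so $L$ embeds in $D$. This is the field used in \eqref{grading}.

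Put $E=D_0$ and $W=\bigoplus_{k\ne0}D_k$. The algebra $E$ is a central division $L$-algebra of degree $m\ge2$, split at all places not above $\Sigma$. Fix a nonzero $j\in D_1$, so that $D_k=j^kE$. We write $P_k$ for the component of $P$ in $D_k$.

\begin{lemma}\label{poly}
Let $A$ be $D$ or $E$, let $F$ be its centre, and let $g_0\in A$ generate a maximal subfield. Let $\cU$ be a neighbourhood of $g_0$. Then every monic $f\in F[t]$ of degree $\deg A$ that is close enough to the reduced characteristic polynomial of $g_0$ is the reduced characteristic polynomial of an element of $\cU$.
\end{lemma}

\begin{proof}
Such an $f$ is separable. The characteristic polynomial map is a submersion at $g_0$, so for each place $w$ above $\Sigma$ there is $g_w\in A_w$ close to $g_0$ with polynomial $f$. Let $f_1$ be an irreducible factor of $f$ and $F_1=F[t]/(f_1)$. Each completion of $F_1$ above $w$ is a factor of the maximal \'etale subalgebra $F_w[g_w]$, and so it splits $A_w$. By the Hasse principle $F_1$ splits $A$. Hence $f_1=f$, and $f$ has a root $g\in A$. The elements $g$ and $g_w$ are conjugate in $A_w$. By weak approximation some conjugate of $g$ lies in $\cU$.
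\end{proof}

The next lemma is our source of open sets.

\begin{lemma}\label{additive}
Let $H$ be a subgroup of $E^\times$ whose image in $E^\times/K^\times$, viewed as an algebraic group over $\Q$, is Zariski dense. Let $\Omega\subset E^\times$ be an open neighbourhood of $1$. Let $M\subset\st W$ be an additive subgroup stable under conjugation by $ghg^{-1}$ for all $h\in H$ and $g\in\st\Omega$. If some $u\in M$ has $u_k\neq0$, then $M\cap\st D_k$ is open in $\st D_k$.
\end{lemma}

\begin{proof}
We first claim that the $\Q$-span of $\Ad(H)$ in $\End_\Q(W)$ is $\prod_{i\ne0}\End_L(D_i)$, where $L$ acts on the right. By density this span is that of $\Ad(E^\times)$, which lies in the product. Write $E\otimes_\Q\overline\Q=\prod_\tau\End(V_\tau)$, with $\tau$ running over the embeddings of $L$. Then $W\otimes_\Q\overline\Q$ is the sum of the spaces $\Hom(V_\tau,V_{\tau'})$ over the pairs $\tau\ne\tau'$ that agree on $K$. These representations of $\prod_\tau\mathrm{GL}(V_\tau)$ are irreducible and pairwise non-isomorphic. So the span has dimension $[L:\Q](\ell-1)m^4$, which proves the claim.

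For $b\in\st E$ let $\rho(b)$ be the endomorphism $w\mapsto w_kb$ of $\st W$, and put
$$\mathcal R=\{b\in\st E;\ \rho(b)M\subset M\}.$$
This is an additive group closed under multiplication. Let $(e_i)$ and $(e_i')$ be dual $L$-bases of $E$ for the reduced trace form, so that $\sum_ie_iae_i'=\Trd(a)$ for all $a\in\st E$. By the claim there is an integer $c\ge1$ such that all $\rho(ce_i)$ and $\rho(ce_i')$ are integral combinations of elements of $\Ad(H)$. Moreover $\Ad(g)\rho(b)\Ad(g)^{-1}=\rho(gbg^{-1})$. Hence $\mathcal R$ contains $ce_i$, $ce'_i$ and $cge_i'g^{-1}$ for all $g\in\st\Omega$. It therefore contains
$$b=\sum_i(ce_i)(cge_i'g^{-1})=c^2\Trd(g)g^{-1}$$
and
$$\sum_i(ce_i)\,b\,(ce_i')=c^4\Trd(g)\Trd(g^{-1}).$$

If $g$ has polynomial $t^m+c_1t^{m-1}+\dots+c_m$, then $\Trd(g)\Trd(g^{-1})=c_1c_{m-1}/c_m$. Choose $g_0\in\Omega$ generating a maximal subfield of $E$, with $c_1c_{m-1}\ne0$. Since $m\ge2$, Lemma \ref{poly} lets us vary $c_m$ freely in a neighbourhood while keeping $c_1$ and $c_{m-1}$ fixed. So $\mathcal R$ contains a nonempty open subset of $\st L$. Multiplying by the $ce_i$ and adding, we see that $\mathcal R$ is open in $\st E$. Finally, $M$ contains $u_k\mathcal R$.
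\end{proof}

We also need two local statements.

\begin{lemma}\label{delta}
Let $x\in\Gamma$ be noncentral, and let $\cC$ consist of $1$ and the $D^\times$-conjugates of $x^{\pm1}$. Then for some $r$ the closure of $K^\times\cC^r$ in $D^\times$ contains an open normal subgroup $\Delta\supset K^\times$ of finite index.
\end{lemma}

\begin{proof}
We work in $D_\Sigma^\times$, where the closure of $\cC$ is stable under conjugation. The adjoint representation on the elements of trace zero is irreducible. So there are conjugates $x_1,\dots,x_s$ of $x$ with $D=K+\sum_i(1-\Ad x_i)D$. The map $(z,g_1,\dots,g_s)\mapsto z\prod_ig_ix_ig_i^{-1}x_i^{-1}$ is then a submersion at the identity. Hence the closure of $K^\times\cC^{2s}$ contains $\prod_v K_v^\times\mathcal O_v$, where $\mathcal O_v$ is a conjugation invariant open neighbourhood of $1$ in $D_v^\times$.

If $D_v$ is a division algebra, then $v$ is finite and $\mathcal O_v$ contains a congruence subgroup $\Delta_v$. Otherwise $D_v=M_q(D')$ with $q\ge2$ and $D'$ a division algebra, and we put $\Delta_v=\SL_1(D_v)$. This group is generated by unipotent elements, all of which lie in $\mathcal O_v$. By Gaussian elimination, each of its elements is a product of boundedly many unipotents and an element of the compact group $\mathrm{diag}(1,\dots,1,\SL_1(D'))$. So $\Delta_v$ lies in a power of $\mathcal O_v$. In both cases $K_v^\times\Delta_v$ is open, normal and of finite index in $D_v^\times$. Take $\Delta=D^\times\cap\prod_vK_v^\times\Delta_v$.
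\end{proof}

\begin{lemma}\label{dense}
The normal subgroup of $D^\times$ generated by the binomials is dense.
\end{lemma}

\begin{proof}
Its closure $B$ in $D_\Sigma^\times$ is normal. Fix $v\in\Sigma$ and regard $D_v^\times$ as a subgroup of $D_\Sigma^\times$. By weak approximation, $B$ contains the invertible elements of $(D_0+D_k)\otimes K_v$ for every $k$. We must show that $B\supset D_v^\times$. Write $D_v=M_q(D')$ with $q=n/n_v$.

Suppose first that $v$ is finite and $n_v\nmid m$, so that $\ell\nmid q$. After conjugation, $L_v$ lies in an unramified maximal subfield $U$ of $D'$, normalized by a uniformizer $\Pi$ of $D'$. Then $U\subset E_v$, and $\Pi$ is homogeneous for \eqref{grading}. If $q=1$, the group $D_v^\times$ is topologically generated by $U^\times$, $\Pi$ and elements $1+a\Pi^i$ with $a\in U$, and these lie in $B$. If $q\ge2$, the noncentral normal subgroup $B\cap D_v^\times$ contains $\SL_1(D_v)$. Its reduced norms include the index $\ell$ subgroup $N_{L_v/K_v}(L_v^\times)$ and the element $\Nrd(\Pi)$ of valuation $q$, so they fill $K_v^\times$.

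In the remaining cases $q\ge2$, so again $B\supset\SL_1(D_v)$. Here either $v$ is real or $v$ splits in $L$, and in both cases $\Nrd(E_v^\times)=\Nrd(D_v^\times)$.
\end{proof}

\section{Centralizers of binomials}\label{central}

From now on $N$ is a normal subgroup of $\st D^\times$ containing a noncentral element of $D$. Taking commutators, we see that $N\cap\Gamma$ is noncentral. By Theorem \ref{margulis} it has finite index in $\Gamma$.

\begin{proof}[Proof of Theorem \ref{open}]
The elements $X$ for which $Z(X)$ is open form a subgroup. Every binomial lies in the group generated by the elements $1+y$ with $0\ne y\in\st D_k$ and $k\neq0$. Indeed, $y=(1+y)(1+y^{-1})^{-1}$, and the elements $y$ generate a group containing $\st E^\times$. So we may take $X=1+y$. As $\ell$ is prime, we may replace $\sigma$ by a power and assume that $y\in\st D_1$. Then $1,y,\dots,y^{\ell-1}$ is a basis of $\st D$ as a right $\st E$-space.

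Put $Z=Z(X)$. Let $\mathcal S$ be the group of right $\st E$-linear automorphisms $s$ of $\st D$ such that
$$s(P)\in ZP\quad\text{for all }P\ne0.$$
It contains the left multiplications by elements of $Z$, in particular by $y$ and by elements of $N$.

\vskip1mm\noindent{\it Step 1: a unipotent element of $\mathcal S$.}
Choose $\gamma\in L\cap N$ of infinite order with $N_{L/K}(\gamma)=1$, and put $\gamma_i=\sigma^i(\gamma)$. Then $\gamma_0/\gamma_1\notin K$. Otherwise this ratio would be an $\ell$-th root of unity, $\gamma^\ell$ would be an element of $K$ of norm one, and $\gamma$ would have finite order. Consider
$$\theta(P)=y^{-1}(XP-\gamma P\gamma^{-1})=P+y^{-1}(P-\gamma P\gamma^{-1}).$$
For $p\in\st E$ we have $\theta(p)=p$ and
$$\theta(y^ip)=y^ip+y^{i-1}(1-\gamma_i/\gamma_0)p\qquad(1\le i\le\ell-1).$$
Thus $\theta$ is an upper unitriangular matrix over $L$, with no zero on the superdiagonal. Also $\theta(P)=y^{-1}(X-\nu)P$, where $\nu=\gamma P\gamma^{-1}P^{-1}\in N$. By Lemma \ref{comm}(1), $\theta\in\mathcal S$.

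\vskip1mm\noindent{\it Step 2: transvections.}
Conjugating $\theta$ by left multiplication by $\gamma^a$ multiplies its $(i-1,i)$ entry by $(\gamma_{i-1}/\gamma_i)^a$. These $\ell-1$ ratios are distinct, so the superdiagonals of the conjugates span $L^{\ell-1}$. An iterated commutator of $\ell-1$ unitriangular matrices differs from the identity only in the corner entry, and that entry is a nonzero multilinear function of the superdiagonals. Hence $\mathcal S$ contains a nontrivial elementary matrix in position $(0,\ell-1)$.

For $a\in\mathbb Z/\ell$ put
$$M_a=\{u\in\st W;\ \text{the map }P\mapsto P+uP_a\text{ belongs to }\mathcal S\}.$$
This is an additive group, and we have shown that $M_{-1}\cap\st D_1\neq0$. Conjugating by left multiplication by $y$ gives $M_a\cap\st D_1\ne0$ for all $a$. The commutator relation for elementary matrices then gives $M_a\cap\st D_k\neq0$ for all $a$ and all $k\ne0$.

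Conjugating by left multiplications also shows that $M_a$ is stable under conjugation by $N\cap\st E^\times$. Let $H=N\cap E^\times$ and $h=[\Gamma:N\cap\Gamma]$. Then $H$ contains $(e^n/\Nrd_D(e))^h$ for every $e\in E^\times$, so its image in $E^\times/K^\times$ is Zariski dense. By Lemma \ref{additive} with $\Omega=E^\times$, each $M_a$ is open in $\st W$.

\vskip1mm\noindent{\it Step 3: the orbit of $1$.}
Fix a nonzero $u\in M_0\cap\st D_1$. Let $p\in\st E$ be close to $1$ and $w\in\st W$ close to $0$. Then $u'=(p-1)u^{-1}$ lies in $M_1$. The element $u''=(w-u)p^{-1}$ is close to $-u$, so it lies in $M_0$. The three corresponding elements of $\mathcal S$ act by
$$1\ \mapsto\ 1+u\ \mapsto\ p+u\ \mapsto\ p+w.$$
Hence $p+w\in Z$, and $Z$ is open.
\end{proof}

Let $\tN$ be the normal subgroup of $\st D^\times$ generated by $N$ and all binomials of $\st D$. Let $\Delta$ be given by Lemma \ref{delta} for some noncentral $x\in N\cap\Gamma$. Then
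\begin{equation}\label{closure}
\st\Delta\ \text{ is contained in the closure of }\ \st K^\times N.
\end{equation}

\begin{coro}\label{tilde}
We have $[\st\Delta,\tN]\subset N$, and $\tN$ is dense in $\st D^\times$.
\end{coro}

\begin{proof}
If $X$ is conjugate to a binomial, then $Z(X)$ is open, hence closed, and it contains $\st K^\times N$. By \eqref{closure} it contains $\st\Delta$. This gives the first assertion. The closure of $\tN$ contains $\st\Delta$ by \eqref{closure}, and it maps onto $\st D^\times/\st\Delta=D^\times/\Delta$ by Lemma \ref{dense}.
\end{proof}

\section{Commutativity modulo binomials}\label{ladder}

\begin{prop}\label{abelian}
The group $\st D^\times/\tN$ is abelian.
\end{prop}

If $\ell=2$, every nonzero element is a binomial. So let $\ell$ be odd. Then $n$ is odd, and $\Sigma$ consists of finite places. We argue by induction on the degree in $j$, in the spirit of the Euclidean arguments of Bass and Tate \cite{BT} for Milnor's $K_2$.

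In this section $\sim$ means commutation modulo $\tN$. For subsets of $D^\times$, we write $\cU\approx\cU'$ if $X\sim X'$ for all $X\in\st\cU$ and $X'\in\st\cU'$. Since $\tN$ is dense, it suffices to find two nonempty open subsets of $D^\times$ with $\cU\approx\cU'$.

For $0\le e\le\ell-1$ put $V_e=D_0+\dots+D_e$. We write its elements as $X=\sum_{i\le e}j^ix_i$ with $x_i\in E$, and call $X$ {\bf monic} if $x_e=1$. For $e\geq1$ and $a\in E$ there is a unique expression $X=Q(j-a)+r$ with $Q\in V_{e-1}$ and $r\in E$. The quotient $Q$ and the remainder $r$ are left $E$-linear in $X$ and polynomial in the coordinates of $a$. We say that $j-a$ {\bf divides} $X$ if $r=0$.

\begin{lemma}\label{base}
There are $a_1,\dots,a_{\ell-1}\in E$ such that the products $T_e=(j-a_1)\cdots(j-a_e)$, with $T_0=1$, have the following properties.
\begin{enumerate}
\item The map $(b_1,\dots,b_e)\mapsto(j-b_1)\cdots(j-b_e)$, from $E^e$ to the monic elements of $V_e$, has bijective differential at $(a_1,\dots,a_e)$.
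\item All $e+1$ coefficients of $T_e$ are nonzero.
\item For $1\le e\le\ell-2$, the element $j-a_e$ does not divide $T_{e+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are Zariski open, so it is enough to satisfy each one separately. For monic $Y\in V_{e-1}$, the differential of $(Y,b)\mapsto Y(j-b)$ at $(Y,0)$ is $(\dot Y,\dot b)\mapsto\dot Yj-Y\dot b$. It is bijective when $Y$ has nonzero constant term. By induction the map in (1) is dominant, which gives (1) and (2) generically.

For (3), take $T_e$ with nonzero constant term $t_0$, and suppose that $j-a_e$ divides $T_e(j-a)$ for every $a\in E$. Then it divides $T_ea$ for every $a\in L$. By the linear independence of the powers of $\sigma$, the element $t_0$ is a left $L$-linear combination of the $T_ea$. But $j-a_e$ does not divide $t_0$.
\end{proof}

We prove the following two statements.

\vskip1mm\noindent
$(\mathrm A_e)$, for $0\le e\le\ell-2$. {\it There are open neighbourhoods $\cU$ of $T_e$ in $V_e$ and $\cU'$ of $T_{e+1}$ in $V_{e+1}$ with $\cU\approx\cU'$.}

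\vskip1mm\noindent
$(\mathrm B_e)$, for $1\le e\le\ell-1$. {\it Let $R^\circ\in V_e$ be sufficiently close to $T_e$ and not divisible by $j-a_e$. Then there are open neighbourhoods $\cV$ of $T_e$ and $\cV'$ of $R^\circ$ in $V_e$ with $\cV\approx\cV'$.}

\vskip1mm
Statement $(\mathrm A_0)$ holds because $\st E^\times\subset\tN$. Statement $(\mathrm B_{\ell-1})$, applied to $R^\circ=T_{\ell-1}+\epsilon$ with small $\epsilon\in K^\times$, gives Proposition \ref{abelian}.

\begin{proof}[Proof that $(\mathrm A_{e-1})$ implies $(\mathrm B_e)$]
Let $\cU,\cU'$ be given by $(\mathrm A_{e-1})$, and let $R^\circ\in\cU'$ be not divisible by $j-a_e$. Take $X$ and $R$ in small neighbourhoods $\cV,\cV'\subset\cU'$ of $T_e$ and $R^\circ$. By Lemma \ref{base}(1) and the inverse function theorem, there is a factorization $X=Y_X(j-a_X)$ in $D_\Sigma$, with $Y_X\in(V_{e-1})_\Sigma$ close to $T_{e-1}$ and $a_X\in E_\Sigma$ close to $a_e$. The remainder of $R$ on division by $j-a_X$ is close to a fixed nonzero element of $E$, so it is invertible in $E_\Sigma$.

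For $a\in E$ write $X=Q(j-a)+r$ and $R=Q'(j-a)+r'$. As $a$ tends to $a_X$, the quotient $Q$ tends to $Y_X$ and $\lambda=rr'^{-1}$ tends to $0$. For a suitable $a\in E$ we therefore have
$$X=\lambda R+Y(j-a),\qquad Y=Q-\lambda Q'\in\cU.$$
Such a decomposition exists for every pair in $\cV\times\cV'$. So it exists for every pair in $\st\cV\times\st\cV'$, with $Y\in\st\cU$ and $\lambda,a\in\st E$. By $(\mathrm A_{e-1})$, the element $Y(j-a)$ commutes modulo $\tN$ with $X$ and with $R$. Hence $X\sim R$: this is clear if $\lambda=0$, and otherwise follows from Lemma \ref{comm}(2).
\end{proof}

\begin{proof}[Proof that $(\mathrm B_e)$ implies $(\mathrm A_e)$, for $1\le e\le\ell-2$]
For $\epsilon\in K^\times$ and monic $P\in V_{e+1}$, define a right $E$-linear endomorphism of $V_e$ by
$$g_P(X)=(1+\epsilon j)X-\epsilon Px_e.$$
For $\nu\in L^\times$ put $P^\nu=\sigma^{-e-1}(\nu)P\nu^{-1}$, which is again monic. Write $T=T_{e+1}$. By Lemma \ref{base}(2), all $e+1$ coefficients of $T-T^\nu\in V_e$ are nonzero when $\nu\notin K$.

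\vskip1mm\noindent{\it Step 1: choice of parameters.}
Fix $\nu_0\in L\setminus K$. Choose $\epsilon$ so small that $g_T$ is invertible, that all coefficients of $g_T^{-1}(T-T^{\nu_0})$ are nonzero, and that $R^\circ=g_T(T_e)$ is as close to $T_e$ as $(\mathrm B_e)$ requires. By Lemma \ref{base}(3), $j-a_e$ does not divide $R^\circ$. Let $\cV\approx\cV'$ be given by $(\mathrm B_e)$.

The monic elements of $V_e$ are the $j^e(1+x)$ with $x\in W_e=D_{-1}+\dots+D_{-e}$. Let $\cB$ be the intersection of $W_e$ with a coset of a compact open subgroup of $(W_e)_\Sigma$, such that $T_e\in j^e(1+\cB)$. Let $\mathcal P$ be an open neighbourhood of $T$ among the monic elements of $V_{e+1}$. We take both so small that:
\begin{itemize}
\item $X\in\cV$ and $g_P(X)\in\cV'$ for all $X\in j^e(1+\cB)$ and $P\in\mathcal P$;
\item the products $(j-b_1)\cdots(j-b_e)$ with $b_i\in E$ are dense in $j^e(1+\cB)$.
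\end{itemize}
The second condition can be met by Lemma \ref{base}(1). The group
$$\Omega=\{g\in E^\times;\ g\cB=\cB=\cB g\}$$
is open. For $P$ near $T$ define $\beta_0\in E$ and $\beta\in W_e$ by
\begin{equation}\label{beta}
\epsilon\,g_P^{-1}(P-P^\nu)=j^e(\beta_0+\beta).
\end{equation}
Choose $\nu$ close to $1$ so that for $P=T$ we have
\begin{equation}\label{conditions}
\begin{gathered}
P^\nu\in\mathcal P,\qquad 1+\beta_0\in\Omega,\qquad \beta+\cB=\cB,\\
\text{all $e$ components of $\beta$ are nonzero.}
\end{gathered}
\end{equation}
This is possible because the last condition is Zariski open in $\nu$ and holds for $\nu_0$. Conditions \eqref{conditions} then hold for all $P$ in an open neighbourhood $\mathcal P_1\subset\mathcal P$ of $T$.

\vskip1mm\noindent{\it Step 2: a group of affine maps.}
Fix $P\in\st\mathcal P_1$ and put $Z=\{X\in\st D^\times;\ X\sim P\}$. Let $\mathcal F$ be the group of affine automorphisms $f$ of the $\st K$-space $\st W_e$ such that $f(\st\cB)=\st\cB$ and
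$$Z\,(1+f(x))=Z\,(1+x)\quad\text{for all }x\in\st\cB.$$
It contains $\Ad(g)$ for $g\in\st\Omega$, since such $g$ lie in $\tN$. We claim that it also contains
$$f(x)=(x+\beta)(1+\beta_0)^{-1}.$$
By \eqref{conditions}, $f(\st\cB)=\st\cB$. For $x\in\st\cB$ put
$$X=j^e(1+x),\qquad X'=X+j^e(\beta_0+\beta)=j^e(1+f(x))(1+\beta_0).$$
By \eqref{beta} we have $g_{P^\nu}(X)=g_P(X')$. Calling this element $R$, we get
$$R=(1+\epsilon j)X-\epsilon P^\nu=(1+\epsilon j)X'-\epsilon P(1+\beta_0).$$
Now $R\in\st\cV'$, while $X$ and $X'$ are congruent modulo $\tN$ to elements of $\st\cV$. So $R\sim X$ and $R\sim X'$. Also $1+\epsilon j\in\tN$, and both $-\epsilon P^\nu$ and $-\epsilon P(1+\beta_0)$ are congruent to $P$. Lemma \ref{comm}(3) gives $XX'^{-1}\in Z$, which proves the claim.

\vskip1mm\noindent{\it Step 3: translations.}
Let $M\subset\st W_e$ be the group of vectors whose translations lie in $\mathcal F$. It is stable under conjugation by $\st\Omega$. Choose $\eta\in L\cap\Omega$ outside $K$. As $\eta$ commutes with $\beta_0$, the map $f^{-1}\Ad(\eta)f\Ad(\eta)^{-1}$ is the translation by $\eta\beta\eta^{-1}-\beta$. All $e$ components of this vector are nonzero. By Lemma \ref{additive} with $H=\Omega$, the group $M$ is open in $\st W_e$.

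Let $x\in\st\cB$. By the choice of $\cB$, the open set $x+M$ contains a point $x'$ such that $j^e(1+x')$ is a product of binomials. Hence $Z\,(1+x)=Z\,(1+x')=Z$, that is, $j^e(1+x)\sim P$. This proves $(\mathrm A_e)$ with $\cU=j^e(1+\cB)E^\times$ and $\cU'=\mathcal P_1E^\times$.
\end{proof}

The proof of Proposition \ref{abelian} is now complete.

\section{Proofs of the main theorems}\label{end}

The last step uses commuting elements with prescribed reduced norms, an idea that goes back to the study of $[\Gamma,\Gamma]$ in \cite{PR84}.

\begin{proof}[Proof of Theorem \ref{second}]
By Proposition \ref{abelian} and Theorem \ref{wang} we have $\st\Gamma\subset\tN$. So Corollary \ref{tilde} gives
\begin{equation}\label{gamma}
[\st\Delta,\st\Gamma]\subset N.
\end{equation}

We show that $[\st\Delta,\st\Delta]\subset N$. Choose $x_0\in D$ generating a maximal subfield, so close to $1/2$ that $x_0$ and $1-x_0$ lie in $\Delta$. If $x$ has reduced characteristic polynomial $f$, then $\Nrd(x)=(-1)^nf(0)$ and $\Nrd(1-x)=f(1)$. We vary the two lowest coefficients of $f$ and apply Lemma \ref{poly}. This gives open neighbourhoods $\cV_1,\cV_2\subset\Delta$ of $x_0$ and $1-x_0$ such that, for all $a\in\cV_1$ and $b\in\cV_2$, there is $x\in D$ with
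$$x,\ 1-x\in\Delta,\qquad\Nrd(x)=\Nrd(a),\qquad\Nrd(1-x)=\Nrd(b).$$

Now let $a,b\in\st\Delta$. Multiplying them by elements of $\st K^\times N$ does not change their commutator modulo $N$. By \eqref{closure} we may therefore assume that $a\in\st\cV_1$ and $b\in\st\cV_2$. Then $a=x\gamma_1$ and $b=(1-x)\gamma_2$, where $x,1-x\in\st\Delta$ and $\gamma_1,\gamma_2\in\st\Gamma\cap\st\Delta$. By \eqref{gamma}, $a$ and $b$ commute modulo $N$.

Thus $\st\Delta$ commutes modulo $N$ with itself and with $\tN$. Since $\tN$ is dense and $\st\Delta$ is open, $\st\Delta\,\tN=\st D^\times$. So the image of $\st\Delta$ in $\st D^\times/N$ is central, and it has finite index. By Schur's theorem, a group whose centre has finite index has a finite commutator subgroup. By Theorem \ref{wang}, this commutator subgroup is $\st\Gamma/(N\cap\st\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Let $\cC\subset\Gamma$ be stable under conjugation by $D^\times$. We may assume that $1\in\cC=\cC^{-1}$. As the centre of $\Gamma$ is finite, we may also assume that $\cC$ contains a noncentral element. Then Theorem \ref{second} applies to $N=\bigcup_r(\st\cC)^r$. Let $g_1=1,g_2,\dots,g_h$ represent the cosets of $N$ in $\st\Gamma$.

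The sets $\bigcup_ig_i(\st\cC)^r$, for $r=1,2,\dots$, form an increasing sequence of ultraproducts of subsets of $\Gamma$, and their union is $\st\Gamma$. By the countable saturation of ultrapowers, one of them equals $\st\Gamma$. For this $r$ we have $N=(\st\cC)^r$. Hence $\cC^{r+1}=\cC^r$, and $\cC$ has width at most $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The set of values of a word in $\Gamma$ is stable under conjugation by $D^\times$, which gives (2).

For (1), let $x\in D^\times\setminus K^\times$, and let $\cC\subset\Gamma$ be the set of products $x'x''^{-1}$ with $x',x''$ conjugate to $x$. This set is infinite, hence noncentral. It has finite width by Theorem \ref{first}, and $\langle\cC\rangle$ has finite index in $\Gamma$ by Theorem \ref{margulis}. Since $x^n\in K^\times\Gamma$, the element $x$ has finite order modulo $K^\times\langle\cC\rangle$. The normal closure of $x$ in $D^\times$ is $\langle x\rangle\langle\cC\rangle$. Its image in $D^\times/K^\times$ therefore consists of products of boundedly many conjugates of $x^{\pm1}$.
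\end{proof}

\end{document}
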